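\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\newtheorem*{thc}{Theorem C}
\newtheorem*{thd}{Theorem D}
\newtheorem*{straume}{Theorem of Straume}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Exotic spheres and Einstein metrics of cohomogeneity one]{Exotic spheres carry no Einstein metrics of cohomogeneity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
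We prove that no exotic sphere admits an Einstein metric, or a Ricci soliton, of cohomogeneity one. The result follows from a sharp bound for an integer in a singular boundary value problem: the Brieskorn manifold $M_d^{2n-1}$ carries an $\SO(2)\times\Or(n)$-invariant Einstein metric if and only if $d<2(n-1)/(n-2)$. This obstruction was previously known for Sasakian metrics.
\end{abstract}

\maketitle

\section{Introduction}
A Riemannian metric $g$ on a closed manifold $M$ is called Einstein if $\Ric=\Lambda g$ for a constant $\Lambda$. This is the case $u=0$ of the equation
\begin{equation}\label{qe}
\Ric+\Hess u-\mu\,du\otimes du=\Lambda g,
\end{equation}
where $u\in C^\infty(M)$, and $\mu\geq0$ and $\Lambda\in\R$ are constants. The solutions with $\mu=0$ are the gradient Ricci solitons. A metric has cohomogeneity one if it is invariant under a compact Lie group whose principal orbits are hypersurfaces. For such metrics \eqref{qe} becomes a system of ordinary differential equations, and many non-round Einstein metrics on standard spheres have been found in this way.

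Some exotic spheres also have cohomogeneity one actions. For $n\geq3$ and $d\geq1$ consider the Brieskorn manifold
\[
M_d^{2n-1}=\{(z_0,z)\in\C\times\C^n\mid z_0^d+z_1^2+\dots+z_n^2=0,\ |z_0|^2+|z|^2=1\}.
\]
The group $\SO(2)\times\Or(n)$ acts on it with cohomogeneity one by
\[
(e^{i\theta},A)\cdot(z_0,z)=(e^{2i\theta}z_0,\,e^{id\theta}Az).
\]
If $n$ is odd and $d\equiv\pm3\bmod 8$, then $M_d^{2n-1}$ is the Kervaire sphere, which is exotic in infinitely many dimensions. The curvature of its invariant metrics has been studied since the work of Back and Hsiang \cite{BH}. Some of them have positive Ricci curvature. Whether one of them is Einstein has, to our knowledge, remained open. We show that the answer is no.

Throughout, \emph{invariant} refers to the group
\[
G=\SO(2)\times\SO(n)\ \text{ if } n\geq5,\qquad G=\SO(2)\times\Or(n)\ \text{ if } n=3,4.
\]

\subsection*{The exponent $d$}
The differential equations for an invariant solution do not depend on $d$. The exponent enters only through a boundary condition, and our main result says which values it can take.

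\begin{tha}
If $M_d^{2n-1}$ carries an invariant solution $(g,u)$ of \eqref{qe}, then
\[
d<\frac{2(n-1)}{n-2}.
\]
\end{tha}

Every exponent which satisfies this inequality occurs for a known Einstein metric. The existence problem is therefore solved for all $n$ and $d$.

\begin{thb}
The manifold $M_d^{2n-1}$ admits an invariant Einstein metric if and only if $d\leq2$ or $(n,d)=(3,3)$. The same holds for Ricci solitons.
\end{thb}

\subsection*{Exotic spheres}
Together with Straume's classification of cohomogeneity one actions on homotopy spheres, Theorem B gives the result in the title.

\begin{thc}
No exotic sphere admits an Einstein metric or a Ricci soliton of cohomogeneity one. Moreover, if a compact connected Lie group acts isometrically with cohomogeneity one on an Einstein homotopy sphere of dimension different from $5$ and $13$, then the action is equivalent to a linear one.
\end{thc}

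\subsection*{Application}
The cases $\mu>0$ show that the obstruction survives when a warped factor is added.

\begin{thd}
Let $d\geq 2(n-1)/(n-2)$ and let $(Q,g_Q)$ be a Riemannian manifold. No metric $g+\phi^2g_Q$ on $M_d^{2n-1}\times Q$, with $g$ and $\phi>0$ invariant, is Einstein.
\end{thd}

\subsection*{Method}
The strategy has a parallel in Siffert's paper \cite{Si} on equivariant harmonic self-maps of spheres. There, too, an integer in a singular boundary condition determines the topology. Siffert bounds it, for solutions of any nodal number, by means of two Lyapunov functions, one for each singular orbit, and of regions in phase space from which the boundary condition cannot be reached. We find such functions and regions for the Einstein equations.

\smallskip
Section \ref{prev} reviews earlier work, and Section \ref{prelim} sets up the boundary value problem. The Lyapunov functions are introduced in Section \ref{lyap}. Theorems A to D are proved in Section \ref{restr}.

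\section{Previous results}\label{prev}

\subsection{Einstein metrics on spheres}
B\"ohm \cite{B1} constructed infinitely many Einstein metrics of cohomogeneity one on each of $\Sph^5,\dots,\Sph^9$. Further examples are due to Foscolo and Haskins \cite{FH}, Chi \cite{Chi}, Nienhaus and Wink \cite{NW}, Buttsworth and Hodgkinson \cite{BuH} and Wang \cite{W}; see also \cite{Si2}. All of them live on standard spheres.

The first Einstein metrics on exotic spheres, including the Kervaire spheres, were found by Boyer, Galicki and Koll\'ar \cite{BGK}. Liu, Sano and Tasin \cite{LST} extended this to all odd-dimensional exotic spheres which bound parallelizable manifolds. These metrics are Sasakian and have few symmetries. So the obstruction in Theorem C concerns the action and not the underlying manifold.

\subsection{Cohomogeneity one actions on homotopy spheres}\label{top}
The action on $M_d^{2n-1}$ was studied in \cite{HH}; see also \cite{BH,GVWZ}. Its singular orbits are
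\[
N_0=\{z_0=0\},\qquad N_1=\{\operatorname{Re}z\text{ and }\operatorname{Im}z\text{ are linearly dependent}\},
\]
of codimensions $2$ and $n-1$. For odd $n$ and $d$, the manifold $M_d^{2n-1}$ is the standard sphere if $d\equiv\pm1\bmod8$ and the Kervaire sphere if $d\equiv\pm3\bmod8$ \cite{Bri}. The Kervaire sphere is standard for $n=3$ and $n=7$ \cite{KM}, and it is exotic whenever $n+1$ is not a power of $2$ \cite{Bro}.

\begin{straume}[\cite{St}]
Up to ineffective kernel, a cohomogeneity one action of a compact connected Lie group on a homotopy sphere is equivalent either to a linear action on a standard sphere, or to an action on $M_d^{2n-1}$ with $n,d\geq3$ odd. In the second case the group is $\SO(2)\times\SO(n)$ or, for $n=7$, possibly its subgroup $\SO(2)\times\mathrm{G}_2$.
\end{straume}

\subsection{What is known about invariant metrics?}\label{known}
Every $M_d^{2n-1}$ has invariant metrics of positive Ricci curvature, see \cite{BH,GZ}. On exotic Kervaire spheres, invariant metrics of positive sectional curvature were excluded in \cite{BH}, and those of non-negative sectional curvature in \cite{GVWZ}.

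Invariant Einstein metrics are known in three cases.
\begin{enumerate}
\item For $d=1$, the map $(z_0,z)\mapsto z/|z|$ identifies the action with a linear action on the round $\Sph^{2n-1}$.
\item For $d=2$, one has the Stiefel manifold $V_2(\R^{n+1})$ with its $\SO(2)\times\Or(n+1)$-invariant Sasaki--Einstein metric.
\item For $(n,d)=(3,3)$, Li and Sun \cite{LS} found a Sasaki--Einstein metric, which is $\SO(2)\times\SO(3)$-invariant; see also \cite{Li}. It is $G$-invariant because $-I\in\Or(3)$ acts like $-1\in\SO(2)$.
\end{enumerate}

The closest predecessor of Theorem A is the Lichnerowicz obstruction of Gauntlett, Martelli, Sparks and Yau \cite{GMSY}. It gives the same inequality for Sasaki--Einstein metrics compatible with the natural Sasakian structure. Its proof uses that $z_0$ is holomorphic on a K\"ahler cone, and so it does not apply to other Einstein metrics.

Without special holonomy, B\"ohm \cite{B2} proved non-existence of invariant Einstein metrics for certain cohomogeneity one actions, and Dancer, Hall and Wang \cite{DHW} extended this to solitons. Those results rest on a sign condition for the traceless Ricci tensor of the principal orbit. In our case the local equations are the same as for the round sphere, so a quantitative argument is needed.

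\section{Preliminaries}\label{prelim}
From now on $(g,u)$ is an invariant solution of \eqref{qe} on $M=M_d^{2n-1}$, and
\[
p=n-2\geq1.
\]
We first choose variables, then derive the differential equations and the boundary conditions, and finally introduce the nodal intervals.

\subsection{The variables}
Let $K\subset G$ be the group $\SO(p)$, respectively $\Or(p)$ if $n=3,4$, acting on the span of $e_3,\dots,e_n$. Let $\gamma:\R\to M$ be a unit speed geodesic whose restriction to $[0,L]$ is a shortest path from $N_0$ to $N_1$. After applying an element of $\SO(n)$, we may assume that $K$ fixes $\gamma$, so that $z\in\C e_1+\C e_2$ along $\gamma$. A rotation of the $(e_1,e_2)$-plane then arranges that $z\in\C e_1$ at $\gamma(L)$.

Let $T$ be the Killing field $\partial_\theta$. For $3\leq j\leq n$, let $R$, $X_j$ and $Y_j$ be the Killing fields of the unit speed rotations in the planes $(e_1,e_2)$, $(e_1,e_j)$ and $(e_2,e_j)$. For $0<t<L$ these fields form a basis of the tangent space of the orbit at $\gamma(t)$.

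The group $K$ acts trivially on $\ft=\operatorname{span}(T,R)$. On the span of the $X_j$ and on the span of the $Y_j$ it acts by its standard representation, which is non-trivial and absolutely irreducible. By Schur's lemma, $\ft$ is orthogonal to all $X_j$ and $Y_j$, and along $\gamma$
\[
\langle X_i,X_j\rangle=f_1^2\delta_{ij},\qquad\langle Y_i,Y_j\rangle=f_2^2\delta_{ij},\qquad\langle X_i,Y_j\rangle=b\,\delta_{ij},
\]
with $f_1,f_2\geq0$. Let $P(t)$ be the Gram matrix of our basis, $S=\frac12P^{-1}P'$ the shape operator, and $r$ the Ricci endomorphism of the orbit. Set $\eta=\tr S-u'$. By the standard curvature formulas \cite{EW,GZ}, equation \eqref{qe} implies
\begin{align}
S'+\eta S&=r-\Lambda,\label{tan}\\
\eta'+\tr S^2+\mu u'^2&=-\Lambda,\label{nor}\\
\tr(S\circ\ad_R)&=0.\label{mix}
\end{align}
The last equation expresses $\Ric(\gamma',R)=0$.

\begin{lemma}
The function $b$ vanishes identically.
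\end{lemma}
\begin{proof}
The map $\ad_R$ vanishes on $\ft$ and sends $(X_j,Y_j)$ to $\pm(Y_j,-X_j)$. Hence \eqref{mix} reads $(f_1^2-f_2^2)b'=(f_1^2-f_2^2)'b$. At $\gamma(L)$ we have $Y_j=0$ and $X_j\neq0$. So $b/(f_1^2-f_2^2)$ is constant near $L$, and the constant is $0$.

For given $u$, equation \eqref{tan} is a regular second order system for $P$ on $(0,L)$. The Lie algebra automorphism which changes the signs of $T$, $R$ and the $Y_j$, and fixes the $X_j$ and $\mathfrak{so}(p)$, shows that this system is invariant under $b\mapsto-b$. Uniqueness of solutions gives $b=0$ everywhere.
\end{proof}

The fields $T$ and $R$ are not orthogonal, and we shall use both ways of orthogonalizing them. Put
\[
a=|T|,\qquad k=\frac{|T\wedge R|}{a},\qquad h=|R|,\qquad c=\frac{|T\wedge R|}{h}.
\]
Thus $k$ is the length of the component of $R$ orthogonal to $T$, and $k\leq h$. We also set
\[
F=f_1f_2,\qquad\chi=\log\frac{f_1}{f_2},\qquad w=e^{-u}aF^p,\qquad V=kw,\qquad y=-\frac{w'}{V}.
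\]
Then $V'=\eta V$. For a function $\varphi$ of $t$ we write
\[
\Delta\varphi=\varphi''+\eta\varphi'=(V\varphi')'/V.
\]

\subsection{The differential equations}
The next lemma contains all consequences of \eqref{tan} and \eqref{nor} that we need.

\begin{lemma}\label{ode}
On $(0,L)$ we have
\begin{align}
\Delta\chi&=\Bigl(\frac{4\cosh\chi}{k^2}-\frac{2p}{F}\Bigr)\sinh\chi,\label{chi}\\
\Delta\log F&=\frac{2p\cosh\chi}{F}-\frac{h^2}{F^2}-2\Lambda,\label{F}\\
\Delta\log h&\geq\frac{ph^2}{2F^2}-\frac{2p\sinh^2\chi}{k^2}-\Lambda,\label{h}\\
\Delta\log c&\leq-2p\Bigl(\frac1{k^2}-\frac1{h^2}\Bigr)\sinh^2\chi-\Lambda,\label{c}\\
ky'&=\frac{a'^2}{a^2}+\mu u'^2+\frac p2\,\frac{F'^2+k^2}{F^2}+\frac p2\Bigl(\chi'^2-\frac{4\sinh^2\chi}{k^2}\Bigr).\label{y}
\end{align}
\end{lemma}
\begin{proof}
Modulo $\mathfrak{so}(p)$ and up to sign, the non-zero brackets of the basis are $[R,X_j]=Y_j$, $[R,Y_j]=X_j$ and $[X_j,Y_j]=R$. The Killing form $B$ takes the value $-2p$ on each of $R,X_j,Y_j$. For an orthonormal basis $(v_i)$ of the tangent space of the orbit, \cite[Corollary 7.38]{Be} states
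\[
\langle r\xi,\xi\rangle=-\tfrac12\sum_i|[\xi,v_i]|^2-\tfrac12B(\xi,\xi)+\tfrac14\sum_{i,j}\langle[v_i,v_j],\xi\rangle^2 .
\]
Let $\sigma$ be the linear form on $\ft$ with $\sigma(T)=0$ and $\sigma(R)=1$, so that $|\sigma|=1/k$. The formula gives
\begin{equation}\label{rt}
\langle r\xi,\xi\rangle=\frac{p}{2F^2}\langle R,\xi\rangle^2-2p\,\sigma(\xi)^2\sinh^2\chi\qquad\text{for }\xi\in\ft .
\end{equation}
On $X_j$ and $Y_j$, respectively, it gives the eigenvalues
\[
r_1=\frac p{f_1^2}-\frac{h^2}{2F^2}+\frac{\sinh2\chi}{k^2},\qquad
r_2=\frac p{f_2^2}-\frac{h^2}{2F^2}-\frac{\sinh2\chi}{k^2}.
\]
By \eqref{tan} we have $\Delta\log f_i=r_i-\Lambda$. The difference and the sum of these two equations are \eqref{chi} and \eqref{F}.

Now fix $\xi\in\{T,R\}$. Let $\hat\xi=\xi/|\xi|$, let $\nu\in\ft$ be a unit vector orthogonal to $\xi$, and put $\beta_\xi=\langle S\hat\xi,\nu\rangle$. We have
\[
(\log|\xi|)'=\langle S\hat\xi,\hat\xi\rangle,\qquad\langle S\hat\xi,\hat\xi\rangle'=\langle S'\hat\xi,\hat\xi\rangle+2\beta_\xi^2,\qquad(\log|T\wedge R|)'=\tr S|_{\ft}.
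\]
Therefore \eqref{tan} yields
\[
\Delta\log|\xi|=\langle r\hat\xi,\hat\xi\rangle+2\beta_\xi^2-\Lambda,\qquad
\Delta\log\frac{|T\wedge R|}{|\xi|}=\langle r\nu,\nu\rangle-2\beta_\xi^2-\Lambda .
\]
For $\xi=R$ we have $\sigma(\hat\xi)^2=h^{-2}\leq k^{-2}$ and $\sigma(\nu)^2=k^{-2}-h^{-2}$. With \eqref{rt} this proves \eqref{h} and \eqref{c}. For $\xi=T$ we obtain
\[
\Delta\log k=\frac{pk^2}{2F^2}-\frac{2p\sinh^2\chi}{k^2}-2\beta_T^2-\Lambda,
\]
and in the frame $(\hat T,\nu)$ of $\ft$ we see that
\[
\tr S^2=\frac{a'^2}{a^2}+\frac{k'^2}{k^2}+2\beta_T^2+\frac p2\Bigl(\frac{F'^2}{F^2}+\chi'^2\Bigr).
\]
Since $ky=k'/k-\eta$, equation \eqref{nor} gives
\[
k'y+ky'=\Delta\log k-\eta\,\frac{k'}k+\tr S^2+\mu u'^2+\Lambda .
\]
Insert the two preceding formulas. The terms $\beta_T^2$ and $\Lambda$ cancel, and $k'^2/k^2-\eta k'/k=k'y$. What remains is \eqref{y}.
\end{proof}

\subsection{The boundary conditions}
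The exponent $d$ appears in the first part of the following lemma.

\begin{lemma}\label{bc}
The functions $a,k,h,c,f_1,f_2$ are smooth on $[0,L]$. They are positive there, except that $k(0)=c(0)=f_2(L)=0$. Moreover:
\begin{enumerate}
\item[(i)] $c'(0)=2$, $k'(0)=2/d$ and $\chi(0)=0$.
\item[(ii)] The functions $a,k,f_1,u$ are even about $L$, and $k(L)=f_1(L)$. With $\tau=L-t$ we have $f_2=\tau+O(\tau^3)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) At $\gamma(0)$ the vector $z$ is a non-zero multiple of $e_1\pm ie_2$. So $T,R,X_j,Y_j$ do not vanish there, while $U=T\pm dR$ vanishes for one choice of sign. In particular $a(0)=d\,h(0)$.

The flow of $U$ fixes $\gamma(0)$ and rotates $X_j$ into $Y_j$, which gives $\chi(0)=0$. The differential $dz_0$ identifies the normal plane of $N_0$ with $\C$, so the flow rotates this plane with speed $2$. Hence $U/t$ is smooth along $\gamma$, and at $t=0$ it has length $2$ and is orthogonal to $R$. It follows that $|T\wedge R|=|U\wedge R|$ is smooth for small $t\geq0$, with derivative $2h(0)$ at $0$. Dividing by $h$ and by $a$ gives $c'(0)=2$ and $k'(0)=2/d$.

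(ii) The group $\SO(n-1)$ of rotations of $e_1^\perp$ fixes $\gamma(L)$. It acts by its standard representation on the normal space of $N_1$ and on the span of $R,X_3,\dots,X_n$, and it fixes $T\neq0$. Thus $T\perp R$ at $\gamma(L)$, and $k(L)=h(L)=f_1(L)>0$.

The normal vector $\gamma'(L)$ is fixed by $K$, so it corresponds to $\pm e_2$. Hence the covariant derivative of $Y_j$ along $\gamma$ has length $1$ at $L$. The isometry $\operatorname{diag}(1,-1,-1,1,\dots,1)$ maps $\gamma(L+\tau)$ to $\gamma(L-\tau)$ and preserves each of our Killing fields up to sign. So $a,k,f_1,u$ and $f_2^2$ are even about $L$, and $f_2^2=\tau^2+O(\tau^4)$.
\end{proof}

\subsection{Nodal intervals}
We do not assume that $\chi$ has a sign. The components of $\{t\in(0,L)\mid\chi(t)\neq0\}$ are called \emph{nodal intervals}. On them we define
\[
Z=\frac{k\chi'}{2\sinh\chi}.
\]
Note that $|\chi|$ increases where $Z>0$ and decreases where $Z<0$.

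\begin{lemma}\label{nodal}
There are finitely many nodal intervals, and $Z(t)\to1$ as $t\to0$. At a zero of $\chi$ in $(0,L)$, the function $Z$ tends to $-\infty$ from the left and to $+\infty$ from the right.
\end{lemma}
\begin{proof}
Write \eqref{chi} as a linear equation $\chi''+\eta\chi'=q\chi$ with $q$ continuous on $(0,L)$. Since $\chi\to\infty$ as $t\to L$, the solution is non-trivial. Its zeros are therefore simple, which gives the last claim, and they can accumulate only at $0$.

By Lemma \ref{bc} we have $t\eta\to1$ and $t^2q\to d^2$ as $t\to0$. So $x=(\chi,t\chi')$ satisfies $|x'|\leq C|x|/t$ near $0$, and Gronwall's inequality bounds $|x|$ from below by a positive multiple of $t^C$. Hence the smooth function $\chi$ vanishes at $0$ to a finite order $m\geq1$, and its zeros do not accumulate there. The lowest order terms of the equation give $m^2=d^2$. Thus $Z\to\frac12k'(0)\,m=1$.
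\end{proof}

\section{Two Lyapunov functions}\label{lyap}
In this section we study the functions
\[
W_+=y-\frac pF,\qquad W_-=y+\frac pF .
\]
They are monotone wherever $|Z|\geq1$, and they determine the direction in which $Z$ crosses the values $\pm1$.

\begin{lemma}\label{mono}
On each nodal interval,
\begin{equation}\label{wZ}
(wZ)'=V\Bigl(-\frac pF+\frac{2\cosh\chi}{k^2}(1-Z^2)\Bigr).
\end{equation}
If $Z(t)=\pm1$, then $Z'(t)=\pm k(t)W_\pm(t)$. If $|Z(t)|\geq1$, then $W_+'(t)\geq0$ and $W_-'(t)\geq0$.
\end{lemma}
\begin{proof}
We have $wZ=V\chi'/(2\sinh\chi)$, so \eqref{wZ} follows from \eqref{chi}. Since $w'=-yV$ and $V=kw$, it is equivalent to
\[
Z'=k\Bigl(yZ-\frac pF\Bigr)+\frac{2\cosh\chi}{k}(1-Z^2).
\]
This proves the second claim. Adding $\pm pkF'/F^2$ to \eqref{y} completes a square:
\[
kW_\pm'=\frac{a'^2}{a^2}+\mu u'^2+\frac p2\Bigl(\frac{F'\pm k}{F}\Bigr)^2+\frac{2p\sinh^2\chi}{k^2}(Z^2-1).
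\]
The third claim follows.
\end{proof}

\begin{remark}
The round sphere has $a=h=1$, $k=c=\sin2t$, $F=\frac12\cos2t$ and $\sinh\chi=\tan2t$. Thus $F'=-k$, $Z\equiv1$ and $W_+\equiv0$. The relations $F'=-k$ and $Z=1$ are the familiar K\"ahler conditions for the quotient by $\SO(2)$, compare \cite{DS}. This is what suggests the definitions of $Z$ and $W_\pm$.
\end{remark}

\subsection{Behavior towards $t=L$}
A solution which enters the region $\{Z\geq1,\ W_+>0\}$ cannot leave it, and then it cannot close up at $N_1$.

\begin{lemma}\label{right}
If $Z(t_0)\geq1$, then $W_+(t_0)\leq0$.
\end{lemma}
\begin{proof}
By Lemma \ref{bc}(ii) we have $f_2'+k/f_1=O(\tau^2)$, and hence
\[
kW_+=u'-\frac{a'}a-p\,\frac{f_1'}{f_1}-\frac{p}{f_2}\Bigl(f_2'+\frac k{f_1}\Bigr)=O(\tau).
\]
So $W_+(t)\to0$ as $t\to L$.

Suppose $W_+(t_0)>0$. If $Z(t_0)=1$, then $Z'(t_0)>0$. After increasing $t_0$ slightly we may thus assume $Z(t_0)>1$. Let $[t_0,t_1)\subset(0,L)$ be the maximal interval on which $\chi\neq0$ and $Z>1$. On it $|\chi|$ and $W_+$ are non-decreasing.

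If $t_1<L$, then $\chi(t_1)\neq0$, so $Z(t_1)=1$ and $Z'(t_1)\leq0$. But Lemma \ref{mono} gives $Z'(t_1)=k(t_1)W_+(t_1)>0$. Hence $t_1=L$, and $W_+\geq W_+(t_0)>0$ up to $L$. This contradicts $W_+\to0$.
\end{proof}

\subsection{Behavior towards $t=0$}
The region $\{Z\leq-1,\ W_-<0\}$ plays the same role for decreasing $t$.

\begin{lemma}\label{left}
If $Z(t_0)\leq-1$, then $W_-(t_0)\geq0$.
\end{lemma}
\begin{proof}
Suppose $W_-(t_0)<0$. If $Z(t_0)=-1$, then $Z'(t_0)>0$. After decreasing $t_0$ slightly we may thus assume $Z(t_0)<-1$. Let $(t_1,t_0]\subset(0,L)$ be the maximal interval on which $\chi\neq0$ and $Z<-1$. On it we have $|\chi|\geq|\chi(t_0)|>0$ and $W_-\leq W_-(t_0)<0$.

Since $\chi(0)=0$, it follows that $t_1>0$. Then $Z(t_1)=-1$ and $Z'(t_1)\leq0$, whereas Lemma \ref{mono} gives $Z'(t_1)=-k(t_1)W_-(t_1)>0$.
\end{proof}

\section{Restrictions on the exponent}\label{restr}
We prove Theorem A in the first subsection and deduce the other theorems afterwards.

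\subsection{Possible exponents}
The plan is to compare the number
\[
I=\Lambda\int_0^LV\,dt
\]
with $w(0)>0$ in two ways.
\begin{itemize}
\item Lemmas \ref{right} and \ref{left} allow us to truncate $Z$ in \eqref{wZ} and to integrate across the zeros of $\chi$. This gives a lower bound for $I/w(0)$ which does not depend on $d$.
\item The inequality for $c$ gives an upper bound, which decreases with $d$.
\end{itemize}

\begin{lemma}\label{lower}
We have $I\geq\dfrac{p}{p+1}\,w(0)$.
\end{lemma}
\begin{proof}
The function $\bar Z=\max(-1,\min(1,Z))$ is locally Lipschitz on each nodal interval. We claim that almost everywhere
\begin{equation}\label{trunc}
\frac{(w\bar Z)'}{V}\geq-\frac pF+\frac{2\cosh\chi}{k^2}(1-\bar Z^2).
\end{equation}
Where $|Z|<1$, this is \eqref{wZ}. Almost everywhere on $\{|Z|\geq1\}$ we have $\bar Z'=0$, so the left hand side is $-y\bar Z$ and the right hand side is $-p/F$. If $Z\geq1$, then $-y\geq-p/F$ by Lemma \ref{right}. If $Z\leq-1$, then $y\geq-p/F$ by Lemma \ref{left}. This proves \eqref{trunc}.

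Next, $f_1+f_2=2\sqrt F\cosh(\chi/2)$. From \eqref{chi}, \eqref{F} and $\chi'^2=4Z^2k^{-2}\sinh^2\chi$ we get
\begin{equation}\label{sum}
\begin{split}
\Delta\log(f_1+f_2)&=\tfrac12\Delta\log F+\tfrac12\tanh(\chi/2)\,\Delta\chi+\frac{\chi'^2}{2(1+\cosh\chi)}\\
&=\frac pF-\frac{h^2}{2F^2}-\Lambda+\frac{2}{k^2}(\cosh\chi-1)(\cosh\chi+Z^2).
\end{split}
\end{equation}
Consider the function
\[
\Psi=w\bar Z+V\Bigl(\log(f_1+f_2)+\frac1p\log h\Bigr)' .
\]
We add \eqref{trunc}, \eqref{sum} and $1/p$ times \eqref{h}. The terms $p/F$ and $h^2/(2F^2)$ cancel. Using $Z^2\geq\bar Z^2$ and the identity
\[
(1-\bar Z^2)\cosh\chi+(\cosh\chi-1)(\cosh\chi+\bar Z^2)-\sinh^2\chi=1-\bar Z^2,
\]
we obtain, almost everywhere,
\[
\Psi'\geq V\Bigl(\frac{2(1-\bar Z^2)}{k^2}-\frac{p+1}{p}\Lambda\Bigr)\geq-\frac{p+1}p\,\Lambda V .
\]

By Lemma \ref{nodal}, $\Psi$ jumps upwards by $2w$ at each of the finitely many zeros of $\chi$ in $(0,L)$. Therefore
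\[
\lim_{t\to L}\Psi(t)-\lim_{t\to0}\Psi(t)\geq-\frac{p+1}{p}\,I .
\]
The functions $f_1+f_2$ and $h$ are smooth and positive on $[0,L]$, and $V(0)=V(L)=w(L)=0$. Hence the first limit is $0$. Since $\bar Z\to1$ as $t\to0$, the second is $w(0)$.
\end{proof}

\begin{lemma}\label{upper}
We have $I<\dfrac2d\,w(0)$.
\end{lemma}
\begin{proof}
Since $k\leq h$, inequality \eqref{c} gives $(Vc'/c)'\leq-\Lambda V$. This is strict for small $t>0$, where $k<h$ and $\chi\neq0$. By Lemma \ref{bc}, the function $Vc'/c=wkc'/c$ tends to $w(0)k'(0)=2w(0)/d$ as $t\to0$, and to $0$ as $t\to L$. Integration over $(0,L)$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem A]
Lemmas \ref{lower} and \ref{upper} give $p/(p+1)<2/d$, and $p=n-2$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The inequality in Theorem A means $d\leq3$ if $n=3$, and $d\leq2$ if $n\geq4$. In these cases Subsection \ref{known} provides invariant Einstein metrics.

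Conversely, let $g$ be an invariant Ricci soliton, for instance an Einstein metric. Ricci solitons on closed manifolds are gradient \cite{Pe}, so $\Ric+\Hess u=\Lambda g$ for some function $u$. Averaging $u$ over $G$ preserves this equation, and Theorem A applies.
\end{proof}

\subsection{Homotopy spheres}
\begin{proof}[Proof of Theorem C]
Suppose that a compact connected Lie group acts non-linearly and with cohomogeneity one on a homotopy sphere $\Sigma$, and that it preserves an Einstein metric or a Ricci soliton. By Straume's theorem, $\Sigma=M_d^{2n-1}$ with $n,d\geq3$ odd. If $n\neq3,7$, the metric is invariant under $G=\SO(2)\times\SO(n)$, which Theorem B excludes. So $n=3$ or $n=7$. Then $\Sigma$ has dimension $5$ or $13$, and it is the standard sphere by Subsection \ref{top}.
\end{proof}

\begin{remark}
For $n=3$ and odd $d$, every $\SO(2)\times\SO(3)$-invariant metric is $G$-invariant. Thus exactly one of the non-linear cohomogeneity one actions on $\Sph^5$ preserves an Einstein metric, namely the one with $d=3$. In dimension $13$ our argument does not cover the subgroup $\SO(2)\times\mathrm{G}_2$, which has more invariant metrics.
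\end{remark}

\begin{question}
Does one of the non-linear actions of $\SO(2)\times\mathrm{G}_2$ on the standard $\Sph^{13}$ preserve an Einstein metric?
\end{question}

\subsection*{Application: warped products}
\begin{proof}[Proof of Theorem D]
By Theorem A we may assume $m=\dim Q\geq1$. If $g+\phi^2g_Q$ has Einstein constant $\Lambda$, then $\Ric_g-m\phi^{-1}\Hess\phi=\Lambda g$ by \cite[Proposition 9.106]{Be}. This is \eqref{qe}, with $u=-m\log\phi$ and $\mu=1/m$, and it contradicts Theorem A.
\end{proof}

\end{document}
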